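\documentclass[11pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{claim}[thm]{Claim}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{define}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{L}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\Var}{Var}
\renewcommand{\vec}[1]{\boldsymbol{#1}}

\title{\bf Shorter LDCs With Logarithmically Many Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct locally decodable codes (LDCs) that encode $K$ symbols into $K^{O((\log\log K)^{2/3})}$ symbols and are decoded with $o(\log K)$ queries. With $O(\log K)$ queries, the shortest length known until now was $K^{O(\log\log K)}$. That length is attained by Reed--Muller codes and by Matching-Vector codes over a large modulus.

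The main step lowers the total degree of a polynomial by a constant factor, at the price of one uniformly distributed query. It adapts a degree reduction of Ball, Podolskii and Prior \cite{BPP26} to polynomials of high degree in few variables, and makes the query nearly linear in $\log K$. We obtain binary linear codes with perfectly smooth decoders, and linear codes over an alphabet of size $(\log K)^{1+o(1)}$ that tolerate a constant fraction of errors.
\end{abstract}

\section{Introduction}

A code $C:\Sigma^K\to\Sigma^N$ is a {\em $(q,\delta,\epsilon)$-Locally Decodable Code} (LDC) if it has a randomized decoder with the following property. Given an index $i$ and access to a word that differs from $C(f)$ in at most $\delta N$ positions, the decoder reads at most $q$ positions and outputs $f_i$ with probability at least $1-\epsilon$ \cite{KT00}. A decoder is {\em perfectly smooth} if it never errs on a codeword and each of its queries is uniform over the $N$ positions. By a union bound, such a decoder gives a $(q,\delta,q\delta)$-LDC for every $\delta$.

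The main question about LDCs is how small $N$ can be, given $K$ and $q$. When $q$ is constant, all known codes have super-polynomial length. Two queries force exponential length over a fixed alphabet \cite{KdW04}. With three queries, Matching-Vector (MV) codes have sub-exponential length \cite{Yek08,Efr09}, and Ball, Podolskii and Prior \cite{BPP26} recently reached $\exp\exp(O((\log\log K)^2))$ by a different method. At the other end, linear length is possible with $K^{o(1)}$ queries \cite{KMRS17}.

Between these regimes lies the point where the known codes become polynomially long. Reed--Muller codes have length $K^{O(1/\epsilon)}$ with $(\log K)^{1+\epsilon}$ queries. With $O(\log K)$ queries their length is $K^{\Theta(\log\log K)}$. These bounds come from the low degree extension \cite{BF90,BFLS91,CGKS98}; see the survey \cite{Yek12}. To our knowledge the second bound has not been improved since.

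\begin{table}[htb]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|}
\hline
queries & length \\
\hline
$3$ & $\exp\exp(O((\log\log K)^2))$ \cite{BPP26} \\
\hline
$o(\log K)$ & $K^{O((\log\log K)^{2/3})}$ (Theorem~\ref{thm:main}) \\
\hline
$O(\log K)$ & $K^{O(\log\log K)}$ (Reed--Muller codes, MV codes) \\
\hline
$(\log K)^{1+\epsilon}$, $0<\epsilon<1$ & $K^{O(1/\epsilon)}$ (Reed--Muller codes) \\
\hline
$\exp(O(\sqrt{\log K\log\log K}))$ & $O(K)$ \cite{KMRS17} \\
\hline
\end{tabular}
\caption{Constructions of LDCs}
\end{table}

{\bf This paper} gives shorter codes in the logarithmic regime, and uses slightly fewer queries as well.

\begin{thm}\label{thm:main}
For every sufficiently large $K$ there is a binary linear code with message length $K$ and codeword length
\[N\leq K^{O((\log\log K)^{2/3})}\]
that has a perfectly smooth decoder with $q=O(\log K/\log\log\log K)$ queries. The decoder is non-adaptive and outputs the sum of the bits it reads.
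\end{thm}

In the language of private information retrieval, this is a scheme with $o(\log K)$ servers, one-bit answers and queries of $O(\log K\,(\log\log K)^{2/3})$ bits. The theorem falls short of the natural goal, which is polynomial length with $O(\log K)$ queries. That question stays open. The improvement is asymptotic, and we do not optimize constants.

The length $K^{\log\log K}$ has a simple cause. Decoding along a line with $\log K$ points requires a field of size $\log K$, so each variable adds $\log\log K$ bits to a query. One can use $b$ times fewer variables, but then the degree grows by a factor of about $2^b$. We use fewer variables and then bring the degree back down in $O(b)$ rounds. Each round costs one query and $O(b\log K)$ random bits. The logarithm of the length is therefore $O(b^2+b^{-1}\log\log K)\cdot\log K$, and we balance the two terms.

The form of a round is due to \cite{BPP26}. There, too, the index is masked, and the query contains padded products of the masked coordinates with hidden bits. A polynomial that is flat to high order on the hidden values then removes the terms of top degree. In \cite{BPP26} every coordinate is multiplied by every hidden bit, so the first round already uses at least $(\log K)^2$ bits, which is too many for us. We multiply each of $O(\log K)$ linear forms in the masked index by just one symbol of an error correcting encoding of the mask. For this to work, every term of high degree must contain a large power of many of the forms. We arrange that with a second code and the Frobenius map (Lemma~\ref{lem:factor}). Passing a remainder of lower degree on to further queries is an older idea, see \cite{BIKR02}.

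\subsection{Comparison with MV codes}

An MV family in $\Z_m^n$ consists of vectors $\vec{u}_1,\ldots,\vec{u}_K$ and $\vec{v}_1,\ldots,\vec{v}_K$ with $\langle\vec{u}_i,\vec{v}_j\rangle\equiv0\pmod m$ exactly when $i=j$. If the nonzero inner products take $q-1$ values, the family gives a $q$-query code of length $m^n$ \cite{Efr09,DGY11}. Dvir and Hu \cite{DH13} proved that $K=O(m^{n/2+8.47})$ for every modulus, and deduced that MV codes cannot have nearly linear length with any number of queries.

Over a large modulus, MV codes match Reed--Muller codes in our regime. Let the $\vec{u}_i$ be the $0/1$ vectors of weight $n/2$, let $\vec{v}_i$ be the complement of $\vec{u}_i$, and let $m$ be a prime between $n/2$ and $n$. This gives $q=O(\log K)$ and $N=K^{O(\log\log K)}$. With the standard decoders, no choice of parameters does better, either for Reed--Muller codes or for MV codes over a prime modulus (Claim~\ref{claim:rm}). We prove no new bounds on the size of MV families.

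Reed--Muller codes with $O(\log K)$ queries also tolerate a constant fraction of errors, over an alphabet of size $O(\log K)$. Our codes can be given the same property, with a slightly larger alphabet.

\begin{thm}\label{thm:robust}
For every sufficiently large $K$ there is a linear $(q,\frac{1}{100},\frac14)$-LDC over a field of size at most $(\log K)^{1+o(1)}$, with message length $K$, codeword length $K^{O((\log\log K)^{2/3})}$ and $q=O(\log K/\log\log\log K)$.
\end{thm}

\subsection{Organization}
Section~\ref{sec-prel} sets up the two auxiliary codes and proves the factoring lemma. Section~\ref{sec-prooflem} proves the main lemma, which is one round of degree reduction. Section~\ref{sec-proofthm} iterates it to prove Theorem~\ref{thm:main}, and Section~\ref{sec-robust} proves Theorem~\ref{thm:robust}.

\section{Preliminaries}\label{sec-prel}

\subsection{Notation and facts about codes}

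Logarithms are to base $2$, and $[a]=\{1,\ldots,a\}$.

\begin{notation}
In the construction, $\F$ is the field with $m=2^b$ elements, where $b\geq4$, and $\K$ is a finite extension of $\F$. For a real $D\geq0$, let $\cP_D$ be the space of polynomials in $\K[X_1,\ldots,X_n]$ of total degree at most $D$. These are formal polynomials, which we never reduce modulo $X_i^m-X_i$.
\end{notation}

Both fields have characteristic $2$. So addition and subtraction coincide, and $(y+y')^s=y^s+y'^s$ whenever $s$ is a power of two.

\begin{define}
A pair of integers $(M,a)$ is {\em admissible} if $M$ is a multiple of $8$ and
\[M\geq4n,\qquad a\geq256,\qquad M\log a\geq8bn.\]
\end{define}

The next two claims are standard Gilbert--Varshamov arguments.

\begin{claim}\label{claim:forms}
If $(M,a)$ is admissible, there are linear forms $\ell_1,\ldots,\ell_M\in\F[X_1,\ldots,X_n]$ such that any $M/2$ of them span all linear forms.
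\end{claim}

\begin{proof}
Choose the forms independently and uniformly. If some $M/2$ of them fail to span, they have a common nonzero root in $\F^n$. Since $2\leq m^{1/4}$, this has probability at most
\[(m^n-1)\cdot2^M\cdot m^{-M/2}<m^{n-M/4}\leq1.\qedhere\]
\end{proof}

\begin{claim}\label{claim:code}
If $(M,a)$ is admissible, there is a map $\gamma:\F^n\to[a]^M$ such that $\gamma(\vec{\alpha})$ and $\gamma(\vec{\alpha}')$ agree in fewer than $M/4$ positions whenever $\vec{\alpha}\neq\vec{\alpha}'$.
\end{claim}

\begin{proof}
At most $2^Ma^{3M/4}\leq a^{7M/8}$ words agree with a given word in $M/4$ or more positions. A greedy choice therefore gives at least $a^{M/8}\geq2^{bn}=|\F^n|$ words.
\end{proof}

We also record the limitation of the earlier constructions. It is used only for comparison. A Reed--Muller code of degree $q-1$ in $n$ variables, decoded along lines, has dimension at most $\binom{n+q}{q}$ and needs a field with more than $q$ elements. Now consider an MV family of size $K$ in $\Z_p^n$, with $p$ prime, whose nonzero inner products form a set $S$ of size $q-1$. The polynomials $\prod_{c\in S}(\langle\vec{u}_i,X\rangle-c)$ are linearly independent, as evaluation at the $\vec{v}_j$ shows. Hence $K\leq\binom{n+q}{q}$, and $p\geq q$. The following claim applies to both.

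\begin{claim}\label{claim:rm}
Fix $C>0$. If $K\leq\binom{n+q}{q}$, $N\geq q^n$ and $2\leq q\leq C\log K$, then $N\geq K^{\Omega(\log\log K)}$.
\end{claim}

\begin{proof}
Put $k=\log K$ and $\nu=n/k$. From $K\leq(e(n+q)/n)^n$ we get $1\leq\nu\log(e+eC/\nu)$, so $\nu$ is bounded below by a positive constant. If $q\geq\sqrt k$, then $\log N\geq\frac12\nu k\log k$. Otherwise $K\leq(n+1)^q$ gives $\log N\geq n\geq2^{\sqrt k}-1$.
\end{proof}

\subsection{Factoring lemma}

A monomial of high degree may involve very few variables. The next lemma rewrites it so that every term involves half of the forms $\ell_j$. Spans of products of linear forms are a well studied subject (see, e.g., \cite{Ber10}), and we need only this elementary case.

\begin{lem}\label{lem:factor}
Let $(M,a)$ be admissible, let $\ell_1,\ldots,\ell_M$ be as in Claim~\ref{claim:forms}, and let $s\geq1$ be a power of two. Every monomial $\mu$ of degree $e\geq sM$ can be written as
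\[\mu=\sum_{T\subseteq[M],\ |T|=M/2}r_T\prod_{j\in T}\ell_j^s,\]
where each $r_T$ is zero or homogeneous of degree $e-sM/2$.
\end{lem}

\begin{proof}
We show by induction on $t=0,1,\ldots,M/2$ that there is such an expression with $|T|=t$ and each $r_T$ zero or homogeneous of degree $e-st$. For $t=0$ take $r_\emptyset=\mu$.

Let $t<M/2$ and $|T|=t$. Every monomial of $r_T$ has degree $e-st>sM/2\geq sn$, so it is divisible by $X_i^s$ for some $i$. More than $M/2$ indices lie outside $T$, so $X_i=\sum_{j\notin T}c_j\ell_j$ for some $c_j\in\F$. It follows that
\[X_i^s=\sum_{j\notin T}c_j^s\,\ell_j^s.\]
Make this substitution for one factor $X_i^s$ in every monomial of every $r_T$. Collecting terms according to $T\cup\{j\}$ gives the expression for $t+1$.
\end{proof}

\section{Proof of the Main Lemma}\label{sec-prooflem}

Suppose we want the value of $g\in\cP_D$ at a point $\vec{x}\in\F^n$. We split it into two parts. The first is determined by $g$ and a uniformly distributed string $\tau$. The second is a value of a polynomial of smaller degree, and this polynomial is determined by $g$ and another uniformly distributed string $\rho$.

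\begin{lem}\label{lem:main}
Let $(M,a)$ be admissible, let $D\geq2M$ and put $L=n+(a-1)M$. There are bijections $\pi_{\vec{x}}:\F^L\to\F^L$ for $\vec{x}\in\F^n$, and $\K$-linear maps
\[A_\tau:\cP_D\to\K\quad(\tau\in\F^L),\qquad B_\rho:\cP_D\to\cP_{31D/32}\quad(\rho\in\F^L),\]
such that for all $g\in\cP_D$, $\vec{x}\in\F^n$ and $\rho\in\F^L$,
\begin{equation}\label{eq:main}
g(\vec{x})=A_{\pi_{\vec{x}}(\rho)}(g)+(B_\rho g)(\vec{x}+\vec{\alpha}),
\end{equation}
where $\vec{\alpha}$ consists of the first $n$ coordinates of $\rho$.
\end{lem}

\begin{proof}
Fix $\ell_1,\ldots,\ell_M$ and $\gamma$ as in Claims~\ref{claim:forms} and~\ref{claim:code}. Let $s$ be the largest power of two with $sM\leq D/2$. Then $s\geq1$ and
\begin{equation}\label{eq:s}
sM>D/4.
\end{equation}
Below, $T$ always ranges over the subsets of $[M]$ of size $M/2$.

\subsubsection*{Step 1: Shifting and factoring.}

For each monomial of degree greater than $D/2$ and at most $D$, fix one expression given by Lemma~\ref{lem:factor}. For $\vec{\alpha}\in\F^n$, expand $g(X+\vec{\alpha})$ into monomials and substitute these expressions. We get
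\begin{equation}\label{eq:split}
g(X+\vec{\alpha})=g^{\mathrm{low}}_{\vec{\alpha}}(X)+\sum_Tg_{T,\vec{\alpha}}(X)\prod_{j\in T}\ell_j(X)^s,
\end{equation}
where $\deg g^{\mathrm{low}}_{\vec{\alpha}}\leq D/2$ and $\deg g_{T,\vec{\alpha}}\leq D-sM/2$. For each fixed $\vec{\alpha}$, all these polynomials depend $\K$-linearly on $g$.

\subsubsection*{Step 2: Defining the query.}

Write $\rho=(\vec{\alpha},\beta)$, where $\beta$ has coordinates $\beta_{j,c}$ for $j\in[M]$ and $c\in[a-1]$. Define $\beta_{j,a}$ by the condition
\begin{equation}\label{eq:zerosum}
\sum_{c\in[a]}\beta_{j,c}=0.
\end{equation}
Put $\vec{u}=\vec{x}+\vec{\alpha}$. For $j\in[M]$ and $c\in[a]$, let
\begin{equation}\label{eq:word}
v_{j,c}=\begin{cases}\beta_{j,c}+\ell_j(\vec{u})&\text{if }c=\gamma(\vec{\alpha})_j,\\ \beta_{j,c}&\text{otherwise.}\end{cases}
\end{equation}
We define
\[\pi_{\vec{x}}(\rho)=\tau=\big(\vec{u},(v_{j,c})_{j\in[M],\,c\in[a-1]}\big).\]
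Given $\vec{x}$ and $\tau$, one recovers $\vec{\alpha}=\vec{x}+\vec{u}$ and then $\beta$ from~(\ref{eq:word}). So $\pi_{\vec{x}}$ is a bijection. The omitted coordinates satisfy
\begin{equation}\label{eq:last}
v_{j,a}=\ell_j(\vec{u})+\sum_{c\in[a-1]}v_{j,c}
\end{equation}
by~(\ref{eq:zerosum}), so they are determined by $\tau$ alone.

\subsubsection*{Step 3: Defining the answer.}

If $\vec{\alpha}'\neq\vec{\alpha}''$, the restrictions of $\gamma(\vec{\alpha}')$ and $\gamma(\vec{\alpha}'')$ to $T$ differ in more than $M/2-M/4=M/4$ positions. Hence for each $z\in[a]^T$ there is at most one $\vec{\alpha}'$ such that $z$ differs from $\gamma(\vec{\alpha}')|_T$ in fewer than $M/8$ positions. Put $G_{T,z}=g_{T,\vec{\alpha}'}$ if such an $\vec{\alpha}'$ exists, and $G_{T,z}=0$ otherwise.

For any $\tau=(\vec{u},v)\in\F^L$, complete $v$ by~(\ref{eq:last}) and define
\begin{equation}\label{eq:answer}
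A_\tau(g)=\sum_T\sum_{z\in[a]^T}G_{T,z}(\vec{u})\prod_{j\in T}v_{j,z_j}^s.
\end{equation}
This depends only on $\tau$ and $g$, and it is $\K$-linear in $g$.

\subsubsection*{Step 4: Bounding the degree of the remainder.}

Fix $\rho=(\vec{\alpha},\beta)$. For $I\subseteq T$, let $Z(T,I)$ be the set of $z\in[a]^T$ that agree with $\gamma(\vec{\alpha})$ on $T\setminus I$. Define the polynomial
\[H_{T,I}(X)=\Bigg(\prod_{j\in T\setminus I}\ell_j(X)^s\Bigg)\sum_{z\in Z(T,I)}G_{T,z}(X)\prod_{j\in I}\beta_{j,z_j}^s.\]
It is determined by $\rho$ and $g$, is linear in $g$, and does not involve $\vec{x}$.

Now let $\tau=\pi_{\vec{x}}(\rho)$. Since $s$ is a power of two, (\ref{eq:word}) shows that $v_{j,c}^s$ equals $\beta_{j,c}^s+\ell_j(\vec{u})^s$ if $c=\gamma(\vec{\alpha})_j$, and $\beta_{j,c}^s$ otherwise. Expand each product in~(\ref{eq:answer}), and let $I$ be the set of factors from which the $\beta$ term is taken. This gives
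\begin{equation}\label{eq:expand}
A_\tau(g)=\sum_T\sum_{I\subseteq T}H_{T,I}(\vec{u}).
\end{equation}
There are three kinds of terms.
\begin{itemize}
\item If $I=\emptyset$, then $Z(T,I)=\{\gamma(\vec{\alpha})|_T\}$, and so $H_{T,\emptyset}=g_{T,\vec{\alpha}}\prod_{j\in T}\ell_j^s$.

\item If $0<|I|<M/8$, then $G_{T,z}=g_{T,\vec{\alpha}}$ for every $z\in Z(T,I)$. By~(\ref{eq:zerosum}),
\[\sum_{z\in Z(T,I)}\prod_{j\in I}\beta_{j,z_j}^s=\prod_{j\in I}\sum_{c\in[a]}\beta_{j,c}^s=\prod_{j\in I}\Bigg(\sum_{c\in[a]}\beta_{j,c}\Bigg)^s=0.\]
Hence $H_{T,I}=0$.

\item If $|I|\geq M/8$, then by~(\ref{eq:s}),
\[\deg H_{T,I}\leq s\left(\frac M2-|I|\right)+D-\frac{sM}{2}\leq D-\frac{sM}{8}<\frac{31}{32}D.\]
\end{itemize}
Define
\[B_\rho g=g^{\mathrm{low}}_{\vec{\alpha}}+\sum_T\ \sum_{I\subseteq T,\ |I|\geq M/8}H_{T,I}.\]
This lies in $\cP_{31D/32}$ and is linear in $g$. When we add $(B_\rho g)(\vec{u})$ to~(\ref{eq:expand}), the terms of the third kind cancel. By~(\ref{eq:split}), what remains is $g(\vec{u}+\vec{\alpha})=g(\vec{x})$. This proves~(\ref{eq:main}).
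\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec-proofthm}

We apply Lemma~\ref{lem:main} until the degree is small, and then decode along a line. The outcome is stated as a lemma, since both theorems use it.

\begin{lem}\label{lem:tables}
Let $K$ be sufficiently large and $k=\log K$. There are positive integers $J=O((\log k)^{1/3})$ and $d=O(k/\log\log k)$, a field $\K$ of characteristic $2$ with $3d<|\K|\leq k^{1+o(1)}$, a set $\Omega$ whose size is a power of two with
\[\log|\Omega|=O\big(k(\log k)^{2/3}\big),\]
and a $\K$-linear map from messages $f\in\K^K$ to tables $W_1,\ldots,W_{J+1}:\Omega\to\K$, with the following property.

For every $t\in[K]$ there are jointly distributed random elements $\omega_1,\ldots,\omega_J$ and $\omega(\lambda)$, $\lambda\in\K\setminus\{0\}$, of $\Omega$, not depending on $f$, each of which is uniform. For every outcome and every $f$ there is a univariate polynomial $p$ over $\K$ of degree at most $d$ such that
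\begin{equation}\label{eq:decode}
f_t=\sum_{i=1}^JW_i(\omega_i)+p(0),\qquad p(\lambda)=W_{J+1}(\omega(\lambda))\quad\text{for all }\lambda\neq0.
\end{equation}
\end{lem}

\begin{proof}
{\em Parameters.} Put $b=\lceil(\log k)^{1/3}\rceil$, $m=2^b$ and $n=\lceil k/b\rceil$. For large $K$ we have $b\geq256$ and $k\leq bn\leq2k$. The two pairs
\[(M',a')=(8bn,\,256),\qquad(M'',a'')=\big(8\lceil bn/\log b\rceil,\,b\big)\]
are admissible, and $1\leq M'/M''\leq\log b$. Let $d=2M''$, which is $O(k/\log\log k)$. Let $\K$ be the smallest extension of $\F$ with more than $3d$ elements. Then $|\K|\leq3dm\leq k^{1+o(1)}$.

Put $D_i=(31/32)^i\,mn$, and note that $D_0\geq2M'\geq d$. Let $J$ be the least index with $D_J<d$. Since $d\geq n$, we have $J=O(b)$. In round $i\in[J]$ we apply Lemma~\ref{lem:main} with $D=D_{i-1}$. We use the pair $(M',a')$ if $D_{i-1}\geq2M'$. Otherwise we use $(M'',a'')$, which is allowed because $D_{i-1}\geq d=2M''$. Denote the resulting objects by $L_i$, $\pi^{(i)}$, $A^{(i)}$ and $B^{(i)}$.

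A round of the first kind has $L_i=O(k)$, and there are $O(b)$ of them. A round of the second kind has $L_i=O(bk/\log b)$, and there are $O(\log\log b)$ of them. So $\sum_iL_i=O(bk)$. Let
\[\Omega=\F^{L_1}\times\cdots\times\F^{L_J}\times\K^n.\]
Then $\log|\Omega|=O(b^2k+n\log k)=O(k(\log k)^{2/3})$.

\smallskip
{\em Tables.} Since $m^n\geq K$, we can identify $[K]$ with a subset of $\F^n$. Let $g\in\cP_{D_0}$ be the unique polynomial with all individual degrees less than $m$ that equals $f$ on this subset and vanishes on the rest of $\F^n$. Starting from $g$, define recursively
\[g_{\rho_1,\ldots,\rho_i}=B^{(i)}_{\rho_i}\,g_{\rho_1,\ldots,\rho_{i-1}}\in\cP_{D_i}.\]
For $\omega=(\rho_1,\ldots,\rho_J,\vec{y})\in\Omega$, put
\[W_i(\omega)=A^{(i)}_{\rho_i}(g_{\rho_1,\ldots,\rho_{i-1}})\quad(i\in[J]),\qquad W_{J+1}(\omega)=g_{\rho_1,\ldots,\rho_J}(\vec{y}).\]
Every entry is $\K$-linear in $f$.

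\smallskip
{\em Queries.} Let $\vec{x}_0\in\F^n$ be the point identified with $t$. Pick $(\rho_1,\ldots,\rho_J,\vec{y})\in\Omega$ uniformly. Let $\vec{\alpha}_i$ consist of the first $n$ coordinates of $\rho_i$, and put
\[\vec{x}_i=\vec{x}_{i-1}+\vec{\alpha}_i,\qquad\tau_i=\pi^{(i)}_{\vec{x}_{i-1}}(\rho_i).\]
Define
\[\omega_i=(\rho_1,\ldots,\rho_{i-1},\tau_i,\rho_{i+1},\ldots,\rho_J,\vec{y}),\qquad\omega(\lambda)=(\rho_1,\ldots,\rho_J,\vec{x}_J+\lambda\vec{y}).\]
If we fix all components other than $\rho_i$, then $\vec{x}_{i-1}$ is fixed and $\rho_i\mapsto\tau_i$ is a bijection. Hence $\omega_i$ is uniform. Likewise $\omega(\lambda)$ is uniform for $\lambda\neq0$, because $\vec{y}\mapsto\vec{x}_J+\lambda\vec{y}$ is a bijection once $\rho_1,\ldots,\rho_J$ are fixed.

By~(\ref{eq:main}), for every $i\in[J]$,
\[g_{\rho_1,\ldots,\rho_{i-1}}(\vec{x}_{i-1})=W_i(\omega_i)+g_{\rho_1,\ldots,\rho_i}(\vec{x}_i).\]
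Summing over $i$ gives~(\ref{eq:decode}) with $p(\lambda)=g_{\rho_1,\ldots,\rho_J}(\vec{x}_J+\lambda\vec{y})$. The degree of $p$ is at most $D_J<d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
View $f\in\{0,1\}^K$ as a vector over $\K$. Take the tables of Lemma~\ref{lem:tables} and write $W(\omega)=(W_1(\omega),\ldots,W_{J+1}(\omega))$. Fix an $\F_2$-linear map $\sigma:\K\to\F_2$ with $\sigma(1)=1$. The codeword has one position for each $(\omega,\vec{z})\in\Omega\times\K^{J+1}$, and that position holds the bit $\sigma(\langle\vec{z},W(\omega)\rangle)$. This code is $\F_2$-linear, and
\[\log N=\log|\Omega|+(J+1)\log|\K|=O\big(k(\log k)^{2/3}\big).\]

Fix distinct nonzero $\lambda_0,\ldots,\lambda_d\in\K$. By Lagrange interpolation, $p(0)$ is a fixed linear combination of $p(\lambda_0),\ldots,p(\lambda_d)$. So~(\ref{eq:decode}) expresses $f_t=\sigma(f_t)$ as a sum of $J+d+1$ bits of the form $\sigma(cW_i(\omega))$. In each of them $c$ and $i$ are fixed and $\omega$ is uniform. Such a bit is the sum of the codeword entries at $(\omega,\vec{z})$ and $(\omega,\vec{z}+c\vec{e}_i)$, where $\vec{e}_i$ is the $i$th unit vector. If $\vec{z}$ is chosen uniformly and independently, each of these two positions is uniform. The number of queries is $2(J+d+1)=O(\log K/\log\log\log K)$.
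\end{proof}

\section{The case of a constant fraction of errors}\label{sec-robust}

Errors on the line can be corrected as for Reed--Muller codes. The remaining $J$ values in~(\ref{eq:decode}) must all be read correctly. For this we store each table entry in many pairwise independent blocks. This is a simple form of the distance amplification of \cite{AEL95}, which was applied to LDCs in \cite{KMRS17}.

\begin{proof}[Proof of Theorem~\ref{thm:robust}]
Take the tables of Lemma~\ref{lem:tables}. Identify $\Omega$ with the finite field of the same size. Let $h=40J$ and fix distinct $\theta_1,\ldots,\theta_h\in\Omega$. For $(\xi,\zeta)\in\Omega^2$, let $Y(\xi,\zeta)\in\K^{h(J+1)}$ be the vector with coordinates
\[Y(\xi,\zeta)_{j,i}=W_i(\xi+\theta_j\zeta),\qquad j\in[h],\ i\in[J+1].\]
The codeword has one block for each $(\xi,\zeta)$, listing $\langle\vec{z},Y(\xi,\zeta)\rangle$ for all $\vec{z}\in\K^{h(J+1)}$. This code is $\K$-linear, and
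\[\log N=2\log|\Omega|+h(J+1)\log|\K|=O\big(k(\log k)^{2/3}\big).\]

A {\em probe} for $W_i(\omega)$ picks $j$, $\zeta$ and $\vec{z}$ uniformly. It reads positions $\vec{z}$ and $\vec{z}+\vec{e}_{j,i}$ of the block $(\omega-\theta_j\zeta,\zeta)$ and returns their difference.

Fix a received word with at most a $\delta=\frac1{100}$ fraction of errors. Let $\eta(\xi,\zeta)$ be the fraction of errors in block $(\xi,\zeta)$, and let $\bar\eta\leq\delta$ be its mean. Put
\[\phi_j(\omega)=\E_\zeta\,\eta(\omega-\theta_j\zeta,\zeta),\qquad\phi=\frac1h\sum_{j=1}^h\phi_j.\]
A probe for $W_i(\omega)$ fails with probability at most $2\phi(\omega)$, and $\phi$ has mean $\bar\eta$.

We show that $\phi$ is concentrated. For uniform $(\xi,\zeta)$, the elements $\xi+\theta_j\zeta$ are uniform and pairwise independent. So the functions $\psi_j(\xi,\zeta)=\phi_j(\xi+\theta_j\zeta)-\bar\eta$ are pairwise orthogonal. Also $\psi_j$ is the conditional expectation of $\eta-\bar\eta$ given $\xi+\theta_j\zeta$, so $\E[\eta\psi_j]=\E[\psi_j^2]=\Var\phi_j$. Therefore
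\[0\leq\E\Big[\Big(\eta-\sum_j\psi_j\Big)^2\Big]=\E[\eta^2]-\sum_j\Var\phi_j\leq\delta-\sum_j\Var\phi_j.\]
By convexity, $\Var\phi\leq\delta/h$. Chebyshev's inequality now gives
\begin{equation}\label{eq:cheb}
\Pr_\omega\Big[\phi(\omega)>\frac1{10}\Big]\leq\frac{\delta/h}{(0.09)^2}<\frac2h=\frac1{20J}.
\end{equation}

The decoder samples the points of Lemma~\ref{lem:tables}. For each $i\in[J]$ it makes $O(\log J)$ independent probes for $W_i(\omega_i)$ and keeps the most frequent answer. If $\phi(\omega_i)\leq\frac1{10}$, each probe fails with probability at most $\frac15$. By the Chernoff bound, the answer kept is then wrong with probability at most $\frac1{20J}$. Each $\omega_i$ is uniform, so by~(\ref{eq:cheb}) all $J$ values are correct except with probability at most $\frac1{10}$.

Next the decoder makes one probe for $W_{J+1}(\omega(\lambda))$ at each of $3d$ fixed nonzero values $\lambda$. Each $\omega(\lambda)$ is uniform, so the expected number of failed probes is at most $6\delta d$. By Markov's inequality, $d$ or more of them fail with probability at most $6\delta$. Two distinct polynomials of degree at most $d$ differ on at least $2d$ of the $3d$ points. So if fewer than $d$ probes fail, the polynomial of degree at most $d$ closest to the answers is $p$.

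The decoder then obtains $f_t$ from~(\ref{eq:decode}). It errs with probability at most $\frac1{10}+\frac6{100}<\frac14$. The number of queries is $6d+O(J\log J)=O(\log K/\log\log\log K)$.
\end{proof}

\end{document}
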